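\documentclass[10pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Af}{\mathbf{A}_f}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\Td}{T^{\mathrm{der}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
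\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\red}{red}

\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[The Harris--Venkatesh conjecture over totally real fields]{On Picard modular surfaces and the Harris--Venkatesh conjecture over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Harris--Venkatesh conjecture expresses the action of derived Hecke operators on a weight one form in terms of discrete logarithms of units. For forms over $\Q$ with complex multiplication, it is known by work of Darmon--Harris--Rotger--Venkatesh, Lecouturier and R.~Zhang. We prove it for every parallel weight one form with complex multiplication over an arbitrary totally real field, with exact sign and modulo all powers of almost all primes. Over a real quadratic field we obtain Horawa's derived Hecke conjecture for these forms in all degrees. The units arise as values of rational functions on Picard modular surfaces, which we compute along the supersingular locus.
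\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we extend the imaginary dihedral case of the Harris--Venkatesh conjecture from $\Q$ to all totally real fields. The conjecture is stated in \cite{HV}, and its version for Hilbert modular forms is due to Horawa \cite{Hor}.

Let $F$ be a totally real field of degree $n$. Let $g$ be a cuspidal Hilbert newform over $F$ of parallel weight one and conductor $\fn$, with Fourier coefficients $a(\mathfrak{m})$. Let $\rho : \Gal(H/F) \to \GL_2(R)$ be its Artin representation. Here $R=\cO_E[1/N_0]$, where $E\subset\CC$ is a number field and $N_0$ is a sufficiently divisible integer. Let $X$ be a toroidal compactification over $R$ of the Hilbert modular variety for $\GL_2$ of level $U_1(\fn)$ (an orbifold if $\fn$ is small), and let $\omega$ be the Hodge line bundle. The $g$-isotypic part $\cH^i$ of $H^i(X,\omega)$ has rank $\binom{n}{i}$, and the unit group
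$$U_g=(\cO_H^{\times}\otimes \Ad^0\rho)^{\Gal(H/F)}$$
has rank $n$ \cite[\S 1]{Hor}.

Let $p\nmid N_0$ be a prime and $t\geq 1$. Let $\fq\nmid\fn$ be a prime of $F$ whose norm $q$ is congruent to $1$ modulo $p^t$, and fix a homomorphism $\log:\FF_{\fq}^{\times}\to\Z/p^t\Z$. The character $\left(\begin{smallmatrix} a&b\\c&d\end{smallmatrix}\right)\mapsto\frac12\log(a/d)$ of $U_0(\fq)$ defines an \'etale cover of $X_0(\fq)$, and hence the \emph{Shimura class} $\fS_{\fq}\in H^1(X_0(\fq)_{R/p^t},\cO)$. Let $\pi_1,\pi_2:X_0(\fq)\to X$ be the degeneracy maps, normalised so that $V_{\fq}g:=\pi_2^*g$ has Fourier coefficients $a(\mathfrak{m}\fq^{-1})$. The derived Hecke operator is
$$\Td_{\fq}=\pi_{1*}(\fS_{\fq}\cup\pi_2^*(\cdot)) : H^i(X_{R/p^t},\omega)\to H^{i+1}(X_{R/p^t},\omega).$$

For $u=\sum u_j\otimes M_j\in U_g$ and $s\in\Gal(H/F)$, put
$$u[s]=\sum u_j\otimes\Tr(M_j\rho(s)^{-1})\in\cO_H^{\times}\otimes R .$$
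This element is fixed by $s$. If $\fQ\mid\fq$ is a prime of $H$, reducing $u[\Fr_{\fQ}]$ modulo $\fQ$ gives a map $\red_{\fq}:U_g\to\FF_{\fq}^{\times}\otimes R$ which does not depend on $\fQ$. Thus $\log\red_{\fq}$ is an element of $U_g^{\vee}/p^t$.

\begin{conj}[Harris--Venkatesh, Horawa]\label{conj}
For a suitable $N_0$, there is an isomorphism $\xi:U_g^{\vee}\to\cH^1$ such that for all $p$, $t$, $\fq$ and $\log$ as above, we have in $H^1(X_{R/p^t},\omega)$:
\begin{equation}\label{eq_conj}
\Td_{\fq}g=\xi(\log\red_{\fq}).
\end{equation}
\end{conj}

The point is that one map $\xi$, defined over a number field, works for all $p$. One may also use the transposed operator $\pi_{2*}(\fS_{\fq}\cup\pi_1^*(\cdot))$, as in \cite{HV}, together with $\rho(s)$ in place of $\rho(s)^{-1}$. This multiplies both sides of (\ref{eq_conj}) by $-\det\rho(\Fr_{\fQ})$.

Suppose that $F=\Q$ and $\fq=(N)$. Let $g^*$ be the dual form and let $G$ be the trace of $g(z)g^*(Nz)$ to level $N$. Apply (\ref{eq_conj}) to $g^*$ and pair with $g$. After clearing denominators and multiplying by $N_0$, we obtain modulo every $p$ the identity
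\begin{equation}\label{eq_classical}
m_g\cdot\langle G,\fS\rangle=\log(\red_N(u_g))
\end{equation}
of \cite[Conjecture 1.1]{Lec}, in the notation used there. Its first dihedral cases were proved in \cite{DHRV}. They were extended as follows.

\begin{thm}[{\cite[Theorem 1.3]{Lec}, \cite{RZh}}]\label{thm_known}
Let $F=\Q$ and let $g$ be induced from a character $\psi_1$ of a quadratic field $K$, with conjugate $\psi_1'$.
\begin{enumerate}
\item \textup{(Lecouturier)} If $K$ has odd discriminant, $\psi_1/\psi_1'$ is unramified and $p^2\nmid N-1$, then \textup{(\ref{eq_classical})} holds up to a sign depending on $N$ and $p$.
\item \textup{(R.~Zhang)} If $K$ is imaginary, then \textup{(\ref{eq_classical})} holds, even modulo $p^t$.
\end{enumerate}
\end{thm}

Our main result removes the restriction on the base field in the imaginary case.

\begin{thm}\label{main_thm}
Let $F$ be any totally real field, let $K/F$ be any CM extension, and let $\psi_1$ be any finite order Hecke character of $K$ with $\psi_1\neq\psi_1'$. Then Conjecture \ref{conj} holds for $g=\theta_{\psi_1}$.
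\end{thm}

Horawa's conjecture concerns the whole of $\cH^*$. For quadratic fields, the remaining degree follows by duality.

\begin{cor}\label{main_cor}
In Theorem \ref{main_thm}, assume that $F$ is real quadratic. Then $\xi$ extends to a graded isomorphism $\bigwedge^*U_g^{\vee}\to\cH^*$ with $\xi(1)=g$, under which $\Td_{\fq}$ acts as exterior multiplication by $\log\red_{\fq}$.
\end{cor}

\begin{rem}
The proofs in \cite{DHRV,Lec,RZh} go through higher Eisenstein elements, modular units and elliptic units. These tools are special to $\Q$; for instance, a Hilbert modular variety of dimension $n>1$ has no non-constant units. We use none of them. To our knowledge, Theorem \ref{main_thm} is new for every $F\neq\Q$.

Let us also say what we do not prove. We discard finitely many primes $p$. This makes no difference to (\ref{eq_classical}) modulo $p$, but for $F=\Q$ the theorem of \cite{RZh} also covers powers of small primes. For $n\geq3$ we prove only the part of Horawa's conjecture stated above, which concerns the action on $g$ itself. We do not treat forms without complex multiplication.
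\end{rem}

The proof has three steps. First, a Galois deformation argument in the style of Calegari--Geraghty \cite{CG} and Venkatesh \cite{Ven} gives, for each $p^t$ separately, an isomorphism $U_g^{\vee}/p^t\to\cH^1/p^t$ satisfying (\ref{eq_conj}). It gives no link between different primes $p$.

The second step is the main one. Let $\eta$ be a linear form on $\cH^1$, and let $\fq$ be inert in $K$. We multiply $\Td_{\fq}g$ by auxiliary theta series of weight two. The products are trivialised by explicit weight three forms $m$ modulo $p^t$, and $\eta(\Td_{\fq}g)$ is a fixed linear combination of the Fourier coefficients of these forms. The same combination of special divisors on a Picard modular surface is the divisor of a function $\Psi$, which is independent of $\fq$. The supersingular locus of the surface at $\fq$ is a union of Fermat curves, and on each of them $\Psi^{q+1}$ is a product of linear forms. The logarithms of these linear forms are exactly the coefficients of $m$. We conclude that $\eta(\Td_{\fq}g)$ is the logarithm of an algebraic number which depends only on $\fq$ and lies in a fixed finite set.

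In the last step we use primes $\fq$ congruent to $1$ modulo two primes at once to show that a single element of this set works. This is close in spirit to the support problem \cite{CS}. It spares us both the reciprocity law for CM points and the factorisation of the values of $\Psi$.

The second step is a tame counterpart of the formulae of Duke--Li, Ehlen and Viazovska \cite{DL,Ehl,Via}, which express Petersson products of binary theta series through CM values of modular functions. Multiplication by auxiliary theta series is Borcherds' embedding trick \cite{Bor}. The link between special divisors on Fermat curves and the finite Fourier transform appears, for intersection numbers, in the work of Li--Zhang \cite{LZ}.

Section \ref{sec_modp} contains the first step, whose outcome is Proposition \ref{prop_reciprocity}. Section \ref{sec_picard} contains the second, whose outcome is Theorem \ref{thm_finite}. Theorem \ref{main_thm} and Corollary \ref{main_cor} are proved in Section \ref{sec_proof}.

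\section{Derived Hecke operators modulo prime powers}\label{sec_modp}

\subsection{Conventions}\label{subsec_conventions}

From now on $g=\theta_{\psi_1}$ is as in Theorem \ref{main_thm}. Thus $a(\mathfrak{m})$ is the sum of $\psi_1(\mathfrak{c})$ over the integral ideals $\mathfrak{c}$ of relative norm $\mathfrak{m}$, where $\psi_1(\mathfrak{c})=0$ if $\mathfrak{c}$ is not prime to the conductor.

We shall enlarge $N_0$ finitely many times, in a way that depends only on $g$, often without comment. We take both $p$ and $\fq$ prime to $N_0$. This is harmless: the finitely many discarded $\fq$ are congruent to $1$ modulo only finitely many $p$, which we invert at the very end. We may enlarge $H$, which does not change $U_g$. We may also enlarge $E$. Indeed, Proposition \ref{prop_reciprocity} shows that (\ref{eq_conj}) determines $\xi$ modulo every $p$, so a solution over a larger ring descends to $R$. The letter $A$ always denotes a ring $R/\mathfrak{p}^t$ with $\mathfrak{p}\mid p$. As $p$ is unramified in $E$, it suffices to prove (\ref{eq_conj}) over each $A$.

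If $n>1$, let $Y\subset X$ be the open Hilbert modular variety. If $n=1$, let $Y=X$. We use the same convention at all levels. By Lan's higher Koecher principle \cite{Lan}, restriction from $X$ to $Y$ is bijective on $H^0(\omega^k)$ and injective on $H^1(\omega^k)$, over $A$ as well as over $\CC$. At any fixed level, we may assume that the cohomology groups of $X$ under consideration are projective over $R$ and commute with base change. We may also assume that $\cH^*$ is cut out by an idempotent which is a polynomial in Hecke operators at primes dividing $N_0$. These commute with $\Td_{\fq}$, so $\Td_{\fq}$ preserves $\cH^*\otimes A$.

The components $X_{\fb}$ of $X$ are indexed by representatives $\fb$ of the narrow class group. Up to a fixed normalising constant, the expansion of $g$ on $X_{\fb}$ is
$$\sum_{\nu\gg0}a(\nu\fb^{-1})\,\ee(\nu z),\qquad \ee(\nu z)=\exp(2\pi i\Tr(\nu z)).$$
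For $M$ sufficiently divisible, the principal congruence subgroup $\Gamma=\Gamma(M)\subset\SL_2(\cO_F)$ gives a geometrically connected cover $X_{\Gamma}\to X_{\fb}$. We invert $M$ and the degree of this cover, so that $H^1(X_{\fb,A},\omega)$ injects into $H^1(Y_{\Gamma,A},\omega)$. We refer to \cite{Rap} for the integral models and the Fourier expansion principle.

\subsection{A cocycle for the derived Hecke operator}

Let $\sG=\SL_2(\FF_{\fq})$ and let $\sB$ be its upper triangular subgroup. Define $\lambda:\sB\to A$ by $\lambda\left(\begin{smallmatrix} a&*\\0&a^{-1}\end{smallmatrix}\right)=\log a$. Put $\mathsf{u}_b=\left(\begin{smallmatrix} 1&b\\0&1\end{smallmatrix}\right)$ and $\mathsf{w}=\left(\begin{smallmatrix} 0&1\\-1&0\end{smallmatrix}\right)$. The set $\mathsf{R}=\{1\}\cup\{\mathsf{u}_b\mathsf{w}: b\in\FF_{\fq}\}$ represents $\sG/\sB$. For $\gamma\in\sG$ and $r\in\mathsf{R}$, write $\gamma r=r'\,\mathsf{b}(\gamma,r)$ with $r'\in\mathsf{R}$ and $\mathsf{b}(\gamma,r)\in\sB$.

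If $x$ is a $\sB$-invariant element of an $A[\sG]$-module, the corestriction of $\lambda\otimes x$ is the cocycle
$$z_x(\gamma)=\sum_{r\in\mathsf{R}}\lambda(\mathsf{b}(\gamma,r))\,\gamma r x .$$
It is linear in $x$ and compatible with homomorphisms of modules. If $x$ is $\sG$-invariant, then $z_x$ is a homomorphism from the perfect group $\sG$, so $z_x=0$. Write $d\mu$ for the coboundary $\gamma\mapsto\gamma\mu-\mu$. The definition shows that
\begin{equation}\label{eq_coboundary}
\mathsf{b}y=y+\lambda(\mathsf{b})x\ \text{ for all }\mathsf{b}\in\sB\quad\Longrightarrow\quad z_x=d\Big(\sum_{r\in\mathsf{R}}ry\Big).
\end{equation}

Let $A'=A\otimes\Z[\zeta_q]$, which is faithfully flat over $A$. Let $\MM_k=H^0(Y_{\Gamma(M\fq),A'},\omega^k)$, with its action of $\sG=\Gamma(M)/\Gamma(M\fq)$. We say that a cocycle $z:\sG\to\MM_1$ \emph{represents} a class in $H^1(X_{\fb,A},\omega)$ if the corresponding $\omega$-torsor has a section $s$ over $Y_{\Gamma(M\fq),A'}$ with $\gamma s-s=z(\gamma)$. By the definition of the Shimura class, $\fS_{\fq}\cup V_{\fq}g$ comes in the same way from $\lambda\otimes V_{\fq}g\in H^1(\sB,\MM_1)$. The trace $\pi_{1*}$ corresponds to corestriction. Therefore
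\begin{equation}\label{eq_represents}
z_{V_{\fq}g}\ \text{ represents the restriction of }\Td_{\fq}g\text{ to }X_{\fb}.
\end{equation}
When $n=1$ the covers are ramified at the cusps. This does not matter, because the order of inertia is invertible in $A$.

\subsection{Theta series and split primes}\label{subsec_theta}

Let $\Af$ be the finite adeles of $F$. Let $W$ be a totally positive definite hermitian space of rank $k$ over $K$. For a Schwartz function $\Phi$ on $W\otimes_F\Af$, the series
$$\theta(\Phi)=\sum_{v\in W}\Phi(v)\,\ee(\langle v,v\rangle z)$$
is a Hilbert modular form of parallel weight $k$. The map $\theta$ is equivariant for $\SL_2(F)$, which acts on $\Phi$ through the Weil representation \cite{Weil}. The latter is a tensor product of local representations. Each depends only on the local hermitian space and commutes with its unitary group.

Let $\Lambda\subset W_{\fq}$ be a lattice with $\fq\Lambda^{\vee}\subset\Lambda\subset\Lambda^{\vee}$. Then $\SL_2(\cO_{F,\fq})$ acts on functions on $\Lambda^{\vee}/\Lambda$ through $\sG$, by
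\begin{equation}\label{eq_weil}
\begin{gathered}
(\mathsf{u}_b\Phi)(v)=\chi(b\langle v,v\rangle)\Phi(v),\qquad \big(\left(\begin{smallmatrix} a&0\\0&a^{-1}\end{smallmatrix}\right)\Phi\big)(v)=\Phi(av),\\
(\mathsf{w}\Phi)(v)=\pm[\Lambda^{\vee}:\Lambda]^{-1/2}\sum_{v'}\Phi(v')\,\chi(\Tr_{K/F}\langle v',v\rangle).
\end{gathered}
\end{equation}
Here $\chi$ is an additive character of $F_{\fq}$ of conductor $\cO_{F,\fq}$, and the sign is $+$ exactly when $W_{\fq}$ has a self-dual lattice. Suppose that the prime-to-$\fq$ part $\Phi^{\fq}$ is $R$-valued and fixed by $\Gamma$. By the Fourier expansion principle, $\mu\mapsto\theta(\Phi^{\fq}\otimes\mu)$ is then a $\sG$-equivariant map from $A'$-valued functions on $\Lambda^{\vee}/\Lambda$ to $\MM_k$.

\begin{lem}\label{lem_theta}
Fix $\fb$. There are a finite set $\Delta\subset F^{\times}$ and $R$-valued Schwartz functions $\phi_{\delta}$ on $K\otimes_F\Af$, for $\delta\in\Delta$, such that $\phi_{\delta}(0)=0$ and
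$$a(\nu\fb^{-1})=\sum_{\delta\in\Delta}\ \sum_{x\in K,\ \delta x\bar x=\nu}\phi_{\delta}(x)\qquad\text{for all }\nu\in F^{\times}.$$
\end{lem}
\begin{proof}
Consider the pairs $(\mathfrak{a},\delta)$, where $\mathfrak{a}$ is a fractional ideal of $K$ and $\delta N_{K/F}\mathfrak{a}=\fb$. An element $y\in K^{\times}$ acts by $(\mathfrak{a},\delta)\mapsto(y\mathfrak{a},\delta/y\bar y)$. There are finitely many orbits, and each stabiliser is the group $\mu_K$ of roots of unity. The map $(\mathfrak{a},\delta,x)\mapsto x\mathfrak{a}^{-1}$ identifies the orbits of triples with $x\in\mathfrak{a}$ and $\delta x\bar x=\nu$ with the integral ideals of norm $\nu\fb^{-1}$.

Choose representatives of the pairs so that two values of $\delta$ which agree modulo norms are equal. Let $\phi_{\delta}$ be the sum, over the representatives $(\mathfrak{a},\delta)$, of the periodic functions $x\mapsto|\mu_K|^{-1}\psi_1(x\mathfrak{a}^{-1})$ on $\mathfrak{a}$. This gives the formula. If $\psi_1$ is ramified, each summand vanishes near $0$. Otherwise $\phi_{\delta}(0)=|\mu_K|^{-1}\sum\psi_1(\mathfrak{a})^{-1}$. For any ideal $\mathfrak{c}$, this sum is unchanged by multiplication by $\psi_1(\mathfrak{c}/\bar{\mathfrak{c}})$. It therefore vanishes, since $\psi_1\neq\psi_1'$.
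\end{proof}

\begin{lem}\label{lem_split}
If $\fq$ splits in $K$, then $\Td_{\fq}g=0$ and $\red_{\fq}=0$.
\end{lem}
\begin{proof}
Write $\fq\cO_K=\mathfrak{r}\bar{\mathfrak{r}}$. On $X_{\fb}$ we have $g=\sum_{\delta\gg0}\theta(\phi_{\delta})$. The form $g-\psi_1(\mathfrak{r})V_{\fq}g$ is obtained by replacing the component at $\fq$ of each $\phi_{\delta}$ by the indicator function $x$ of $\cO_{K,\fq}\smallsetminus\mathfrak{r}$. Let $y$ be the function $v\mapsto\log(v\bmod\mathfrak{r})$ on the same set. By (\ref{eq_weil}) with $\Lambda=\mathfrak{r}$, these functions satisfy the hypothesis of (\ref{eq_coboundary}). Since $z_g=0$, it follows that $z_{V_{\fq}g}$ is a coboundary. Hence $\Td_{\fq}g=0$ by (\ref{eq_represents}).

In the basis of the induced representation, $\rho(\Fr_{\fQ})$ is diagonal. The diagonal part of $\Ad^0\rho$ is the quadratic character of $K/F$. As $K$ is a CM field, this character does not occur in the units, so $u[\Fr_{\fQ}]=0$ for all $u\in U_g$.
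\end{proof}

\subsection{Prescribing discrete logarithms}

We write $\log_{\fQ}(u)$ for $\log(u\bmod\fQ)$. When necessary, we extend $\log$ to the quadratic extension of $\FF_{\fq}$ as half the logarithm of the norm.

\begin{lem}\label{lem_chebotarev}
Let $\cU$ be the group of $S$-units of $H$, for a finite Galois stable set $S$. Let $s\in\Gal(H/F)$, let $N$ be an integer prime to $N_0$, and let $\ell:\cU^s\to\Z/N\Z$ be a homomorphism. There are infinitely many primes $\fQ$ with $\Fr_{\fQ}=s$, lying over a prime $\fq$ of degree one with $q\equiv1\pmod N$, such that $\ell=\log_{\fQ}$ for some $\log:\FF_{\fq}^{\times}\to\Z/N\Z$.
\end{lem}
\begin{proof}
Let $H_0$ be the fixed field of $s$. The integer $N$ is odd and prime to the degree and discriminant of $H$. Hence $\cU^s/N$ injects into $H_0(\mu_N)^{\times}/N$. The field $H_1=H_0(\mu_N,(\cU^s)^{1/N})$ therefore has Galois group $\Hom(\cU^s,\mu_N)$ over $H_0(\mu_N)$, and it is linearly disjoint from $H$ over $H_0$. Identify $\mu_N$ with $\Z/N\Z$. By the Chebotarev theorem, infinitely many degree one primes of $H_0$ have Frobenius $(s,\ell)$ in $HH_1$. Take for $\log$ the $N$th power residue symbol.
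\end{proof}

For each real place $\sigma$ of $F$, fix an embedding $\overline{F}\subset\CC$ above $\sigma$, and let $c_{\sigma}$ be the corresponding complex conjugation.

\begin{lem}\label{lem_ev}
The map $u\mapsto(u[c_{\sigma}])_{\sigma}$ on $U_g$ is split injective. The elements $\log\red_{\fq}$ span $U_g^{\vee}\otimes A$.
\end{lem}
\begin{proof}
Let $u=\sum u_j\otimes M_j$. The matrix $\sum\log|u_j|_{\sigma}\,M_j$ has trace zero and commutes with $\rho(c_{\sigma})$, so it is a multiple of $\rho(c_{\sigma})$. It therefore vanishes if $u[c_{\sigma}]=0$. If this holds for all $\sigma$, then by Galois invariance the logarithm of $u$ vanishes at every infinite place of $H$. Thus $u=0$ by Dirichlet's theorem. The map is split after enlarging $N_0$. The second assertion follows from Lemma \ref{lem_chebotarev} with $s=c_{\sigma}$.
\end{proof}

\subsection{Reciprocity}

\begin{prop}\label{prop_reciprocity}
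For each $A$, there is a unique isomorphism $\xi_A:U_g^{\vee}\otimes A\to\cH^1\otimes A$ such that $\Td_{\fq}g=\xi_A(\log\red_{\fq})$ for all $\fq$ and $\log$.
\end{prop}
\begin{proof}
Let $Q$ be a finite set of primes, each with a logarithm $\log_{\fq}$, and let $\tau_{\fq}\in A$. We claim that
\begin{equation}\label{eq_claim}
\sum_{\fq\in Q}\tau_{\fq}\Td_{\fq}g=0\quad\Longrightarrow\quad\sum_{\fq\in Q}\tau_{\fq}\log\red_{\fq}=0 .
\end{equation}
Granting this, Lemma \ref{lem_ev} gives a surjection from a submodule of $\cH^1\otimes A$ onto $U_g^{\vee}\otimes A$. Both modules have $|A|^n$ elements, and the proposition follows.

Let $\alpha_{\fq},\beta_{\fq}$ be the eigenvalues of $\rho(\Fr_{\fQ})$, and put $\tau'_{\fq}=(\alpha_{\fq}^{-1}-\beta_{\fq}^{-1})\tau_{\fq}$. By Lemma \ref{lem_split}, adding or removing split primes changes neither sum in (\ref{eq_claim}). We first remove them all, so that $\beta_{\fq}=-\alpha_{\fq}$ for $\fq\in Q$. Next we apply Lemma \ref{lem_chebotarev} to some $s\in\Gal(H/K)$ with $\psi_1(s)\neq\psi_1'(s)$. This lets us add split primes until $\sum\tau'_{\fq}\log_{\fq}$ vanishes on $\cO_F^{\times}$. All the $\alpha_{\fq}-\beta_{\fq}$ are then units of $A$.

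\emph{Step 1: the trace.} Let $g_Q=\prod_{\fq\in Q}(1-\beta_{\fq}V_{\fq})g$. It is an eigenform for $U_{\fq}$ with eigenvalue $\alpha_{\fq}$. It defines a maximal ideal $\mathfrak{M}$ in the algebra generated by the $U_{\fq}$, the centre, and the Hecke operators at the primes not dividing $p\fn Q$. The trace
$$\Tr:H^i(Y_0(Q)_A,\omega)\to H^i(Y_A,\omega)$$
is injective on the classes killed by a power of $\mathfrak{M}$. Indeed, since $q=1$ in $A$, the Iwahori--Hecke algebra at $\fq$ is the group algebra of $\Z^2\rtimes\{1,\mathsf{s}\}$, and $\pi_1^*\pi_{1*}=1+\mathsf{s}$. The involution $\mathsf{s}$ carries the generalised $(\alpha_{\fq},\beta_{\fq})$-eigenspace of $\Z^2$ to the $(\beta_{\fq},\alpha_{\fq})$-eigenspace. These meet trivially, so $1+\mathsf{s}$ is injective on the first. We apply this to one prime at a time.

We have $\pi_{1*}\pi_1^*g=2g$ and $\pi_{1*}V_{\fq}g=(\alpha_{\fq}^{-1}+\beta_{\fq}^{-1})g$. Also $\pi_{1*}\fS_{\fq}=0$, since $\mathrm{PGL}_2(\FF_{\fq})$ has no character of order $p$. Let $C=\prod_{\fq\in Q}(1-\beta_{\fq}/\alpha_{\fq})\in A^{\times}$. The projection formula gives
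\begin{equation}\label{eq_traces}
\Tr(g_Q)=Cg,\qquad \Tr(\fS_{\fq}\cup g_Q)=\frac{C}{\alpha_{\fq}^{-1}-\beta_{\fq}^{-1}}\,\Td_{\fq}g .
\end{equation}
In particular $H^0(Y_0(Q)_A,\omega)_{\mathfrak{M}}=A\,g_Q$.

\emph{Step 2: a deformation of $g_Q$.} Let $\varepsilon^2=0$. The character $\left(\begin{smallmatrix} a&b\\c&d\end{smallmatrix}\right)\mapsto1+\varepsilon\sum\tau'_{\fq}\log_{\fq}d$ of $U_0(Q)$ is trivial on the central global units. Twisting $\omega$ by it gives a Hecke equivariant extension
$$0\to\omega\to\tilde\omega\to\omega\to0$$
on $Y_0(Q)_A$. On each component the determinants are units, so the connecting map is, up to sign, the cup product with $\sum\tau'_{\fq}\fS_{\fq}$. The image of $g_Q$ under this map has trace zero, by (\ref{eq_traces}) and the hypothesis of (\ref{eq_claim}). It therefore vanishes by Step 1.

Thus $g_Q$ lifts to some $\tilde g\in H^0(\tilde\omega)_{\mathfrak{M}}$. By Step 1 again, this module is free of rank one over $A[\varepsilon]$. So $\tilde g$ is a weight one eigenform of level $U_1(\fn Q)$ over $A[\varepsilon]$.

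\emph{Step 3: class field theory.} By the main theorem of \cite{DDW} (see also \cite{CG} for $F=\Q$), the weight one Hecke algebra modulo $\mathfrak{p}^t$ of level prime to $p$ carries a Galois pseudo-representation which is unramified outside the level, and in particular at $p$. Since $\rho$ is absolutely irreducible modulo $\mathfrak{p}$, the form $\tilde g$ gives a representation $\tilde\rho=(1+\varepsilon\rho')\rho$ over $A[\varepsilon]$, unramified outside $\fn Q$.

At $\fq\in Q$, it is a sum of two characters, and the one lifting $\alpha_{\fq}$ is unramified. This is the usual description at a Taylor--Wiles prime \cite{TW}. It follows from local-global compatibility \cite{Car,Tay}, after multiplying $\tilde g$ by a large power of the Hasse invariant and lifting to characteristic zero. On inertia the other character equals $\det\tilde\rho$. It is therefore $1\pm\varepsilon\tau'_{\fq}\log_{\fq}$, with a sign that does not depend on $\fq$.

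Take for $H$ the field cut out by $\rho$. Then $\rho'$ restricts to a $\Gal(H/F)$-equivariant homomorphism from the idele class group of $H$ to $M_2(A)$. It is unramified at the primes above $\fn$, since we may assume that their norms are not $1$ modulo $p$. On the units at $\fQ\mid\fq$, it is
$$x\mapsto\pm\tau'_{\fq}\log_{\fq}(N_{H_{\fQ}/F_{\fq}}x)\,e_{\fQ},$$
where $e_{\fQ}$ is the projector onto the $\beta_{\fq}$-eigenspace of $\rho(\Fr_{\fQ})$.

Let $u=\sum u_j\otimes M_j\in U_g$. The homomorphism $\rho'$ kills the principal ideles $u_j$. Moreover $\rho(\Fr_{\fQ})^{-1}=\alpha_{\fq}^{-1}+(\beta_{\fq}^{-1}-\alpha_{\fq}^{-1})e_{\fQ}$, and the $M_j$ have trace zero. Summing the local terms, we get
$$0=\sum_j\Tr(M_j\rho'(u_j))=\mp[H:F]\sum_{\fq\in Q}\tau_{\fq}\log\red_{\fq}(u).$$
This proves (\ref{eq_claim}).
\end{proof}

\section{Picard modular surfaces and discrete logarithms}\label{sec_picard}

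\subsection{Linear forms on $H^1$ and Fourier coefficients}

Let $L=K^2$ with its standard hermitian form and orthonormal basis $l_1,l_2$. A \emph{theta difference} is a weight two form
$$f=\theta(\varphi)-\theta(h\varphi),$$
where $\varphi$ is a $\Z$-valued Schwartz function on $L\otimes_F\Af$, $h\in\SU(L)(\Af)$ and $(h\varphi)(l)=\varphi(h^{-1}l)$. A \emph{relation} of level $\Gamma$ is a finite $R$-linear combination $P=\sum_{\nu}P_{\nu}a_{\nu}$ of Fourier coefficients at $\infty$ which vanishes on $M_3(\Gamma)$.

\begin{prop}\label{prop_massey}
Let $\eta:H^1(X_{\fb},\omega)\to R$ be a linear form. There are theta differences $f_1,\dots,f_r$ and, for each sufficiently divisible $M$, relations $P_1,\dots,P_r$ of level $\Gamma(M)$, with the following property for all $A$ and $\fq$. If a cocycle $z$ represents $\mathbf{c}\in H^1(X_{\fb,A},\omega)$, and if $m_i\in\MM_3$ satisfy $dm_i=f_iz$, then
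$$\eta(\mathbf{c})=\sum_iP_i(m_i).$$
\end{prop}
\begin{proof}
Let $\Theta$ be the complex span of the theta differences. It is stable under $\SL_2(F)$. Its elements have no constant term, so they are cusp forms. Let us check that $\Theta\neq0$. The vectors of norm $1$ in $L$ form a countable subset of $L\otimes_F\Af$, which is closed because $L$ is definite. The orbit of $l_1$ under $\SU(L)(\Af)$ is uncountable, so some $h^{-1}l_1$ lies outside this subset. If $\varphi$ is the indicator function of a small neighbourhood of $h^{-1}l_1$, then $a_1(\theta(\varphi))=0<a_1(\theta(h\varphi))$.

The common zero locus of $\Theta$ in the product of upper half planes is closed, proper and stable under $\SL_2(F)$. It is therefore empty. The space $\Theta$ is a union of finite dimensional $\SL_2(\cO_F)$-stable subspaces, whose zero loci are algebraic subsets of the variety of level one. By noetherianity, there are theta differences $f_1,\dots,f_r$ with no common zero away from the cusps.

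If $n=1$, we impose one more condition. In this case $\eta$ is the Serre pairing with a weight one cusp form $g_{\eta}$. We require that at each cusp some $f_i$ vanish to smaller order than $g_{\eta}$. This holds once the span of the $f_i$ contains the $\SL_2(\Z)$-translates of $f(z/k^2)$, for some non-zero $f\in\Theta$ and some large $k$.

Let $\Gamma=\Gamma(M)$ fix the $f_i$, and let $D$ be the boundary of $X_{\Gamma}$. The canonical bundle of $X_{\Gamma}$ is $\omega^2(-D)$, and $\omega$ is nef and big. By the Kawamata--Viehweg theorem, $H^1(X_{\Gamma},\omega^3(-D))$ vanishes over $\CC$, and hence over $R$ and $A$. Let $\mathcal{T}$ be the $\omega$-torsor on $X_{\Gamma}$ defined by $\mathbf{c}$. As $f_i$ is cuspidal, the $\omega^3$-torsor $f_i\mathcal{T}$ is trivial. Choose a section $s_i$ of it over $Y_{\Gamma}$. The differences $f_js_i-f_is_j$ are modular forms of weight five. Their class $\kappa(\mathbf{c})$ in the cokernel of
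$$M_3(\Gamma)^r\to M_5(\Gamma)^{r^2},\qquad(h_i)_i\mapsto(f_jh_i-f_ih_j)_{i,j},$$
does not depend on the $s_i$. The map $\kappa$ is linear and commutes with base change.

Suppose that $\kappa(\mathbf{c})=0$ over $\CC$. For a suitable choice of the $s_i$, the quotients $s_i/f_i$ glue to a meromorphic section of $\mathcal{T}$ which is regular away from the cusps. If $n>1$, then $\mathbf{c}=0$ by the Koecher principle. If $n=1$, then $\eta(\mathbf{c})$ is a sum of residues of $g_{\eta}$ against the polar parts of this section, and these vanish by our extra condition. In both cases $\eta(\mathbf{c})=0$.

After enlarging $N_0$, we can thus write $\eta=\tilde P\circ\kappa$. Here $\tilde P$ is a linear form on $M_5(\Gamma)^{r^2}$, which we express through finitely many Fourier coefficients. Define the $P_i$ by the identity of formal series
$$\sum_iP_i(h_i)=\tilde P\big((f_ih_j-f_jh_i)_{i,j}\big).$$
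Each $P_i$ is a finite sum, and it vanishes on $M_3(\Gamma)$. Finally, let $s$ be a section of $\mathcal{T}$ over the cover with $\gamma s-s=z(\gamma)$. Then $s_i=f_is-m_i$ is $\sG$-invariant, and $f_js_i-f_is_j=f_im_j-f_jm_i$. This gives the formula.
\end{proof}

\subsection{A computation in the finite Weil representation}

Let $\fq$ be inert in $K$, with uniformiser $\varpi$. Let $\mathbb{V}$ be the three-dimensional hermitian space over $K_{\fq}$ which has no self-dual lattice. A lattice $\Lambda\subset\mathbb{V}$ has \emph{type} $j\in\{1,3\}$ if $\Lambda\subset\Lambda^{\vee}\subset\varpi^{-1}\Lambda$ and $\Lambda^{\vee}/\Lambda$ has dimension $j$ over $\FF_{q^2}$.

Fix $\Lambda$ of type $3$. The space $\Lambda^{\vee}/\Lambda$ carries the non-degenerate hermitian form $(v,v')=\varpi\langle v,v'\rangle\bmod\varpi$. The lattices of type $1$ containing $\Lambda$ correspond to its isotropic lines.

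\begin{lem}\label{lem_weil}
Let $\Lambda',\Lambda''\supset\Lambda$ have type $1$, and let $e',e''$ span the corresponding lines. There is an $A'$-valued function $\mu$ on $\Lambda^{\vee}/\Lambda$ such that $d\mu=z_x$ for $x=\mathbf{1}_{\Lambda'}-\mathbf{1}_{\Lambda''}$, and such that
$$\mu(v)=-\log\frac{(e',v)}{(e'',v)}$$
for every isotropic $v$ outside the two lines.
\end{lem}
\begin{proof}
For an isotropic vector $e\neq0$, put $y_e(ae)=\log a$ for $a\in\FF_{q^2}^{\times}$, and $y_e=0$ elsewhere. By (\ref{eq_weil}), the functions $x$ and $y=y_{e'}-y_{e''}$ satisfy the hypothesis of (\ref{eq_coboundary}). So we may take $\mu=y+\sum_b\mathsf{u}_b\mathsf{w}y$.

Let $v$ be isotropic and not proportional to $e$. Then $(e,v)\neq0$, since there is no totally isotropic plane. Let $\chi_0(a)=\chi(\varpi^{-1}\Tr a)$, a non-trivial additive character of $\FF_{q^2}$. We have $q=1$ in $A'$ and $\sum_{a\neq0}\chi_0(a)=-1$. Hence
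$$\sum_b(\mathsf{u}_b\mathsf{w}y_e)(v)=-\sum_{a\neq0}\log(a)\,\chi_0(a(e,v))=-\log\,(e,v)-\sum_{a\neq0}\log(a)\,\chi_0(a).$$
The last sum does not depend on $e$, and $y(v)=0$. The lemma follows.
\end{proof}

\subsection{Special divisors}\label{subsec_divisors}

We recall the results that we need on Picard modular surfaces. Fix a real place $\sigma$, and view $\overline F$ inside $\CC$ accordingly. Let $V$ be a hermitian space over $K$ of signature $(2,1)$ at $\sigma$ and $(3,0)$ at the other real places. Let $\mathrm{Sh}$ be the Shimura surface of $\mathrm{U}(V)$ of some sufficiently small level. For $\nu\gg0$ and a Schwartz function $\Phi$ on $V\otimes_F\Af$ fixed by the level subgroup, let $Z(\nu,\Phi)$ be Kudla's weighted special divisor.

\subsubsection{Modularity}\label{fact_modular}
Suppose that $\Phi(0)=0$. The series $\sum_{\nu\gg0}[Z(\nu,\Phi)]\,\ee(\nu z)$ is a Hilbert modular form of parallel weight $3$ with coefficients in $\mathrm{Pic}(\mathrm{Sh})\otimes\CC$, for a congruence subgroup depending only on $V$ and $\Phi$. This is \cite[Theorem 3.5]{Liu}, which builds on \cite{YZZ}.

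\subsubsection{Uniformisation}\label{fact_unif}
See \cite{RSZ}, \cite[\S\S 6--7]{WZh} and \cite[\S 13]{LZ}. We fix the auxiliary CM abelian variety of these references, and enlarge $H$ and $N_0$. Then $\mathrm{Sh}$ has a smooth model $\cM$ over $\cO_H[1/N_0]$, and the special divisors extend to the Kudla--Rapoport divisors $\cZ(\nu,\Phi)$.

Let $\fQ$ be a prime of $\overline F$ above an inert prime $\fq\nmid N_0$. Let $V'$ be the totally definite space which differs from $V$ exactly at $\sigma$ and $\fq$, so that $V'_{\fq}=\mathbb{V}$. Let $\cN$ be the unitary Rapoport--Zink space of signature $(1,2)$ over $W(\overline{\FF}_q)$. Any isometry $V'\otimes\Af^{\fq}\simeq V\otimes\Af^{\fq}$ gives a morphism from $\cN$ to the completion of $\cM$ at $\fQ$. It is an isomorphism on completed local rings, and the pullback of $\cZ(\nu,\Phi)$ is the locally finite sum of local special divisors
$$\sum_{v\in V',\ \langle v,v\rangle=\nu}\Phi^{\fq}(v)\,\cZ(v).$$

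\subsubsection{The supersingular locus}\label{fact_ss}
See \cite{Vol}, \cite[\S\S 4--5]{KR} and \cite[\S 2, Lemma 6.2.1]{LZ}. A lattice $\Lambda$ of type $3$ gives a closed curve $\cV(\Lambda)\subset\cN$. It is the Fermat curve of degree $q+1$ cut out by the hermitian form in the projective plane of $\Lambda^{\vee}/\Lambda$. A lattice $\Lambda'$ of type $1$ gives a point $y(\Lambda')\in\cN(\overline{\FF}_q)$. If $\Lambda\subset\Lambda'$, this is the point $\Lambda'/\Lambda$ of $\cV(\Lambda)$.

Suppose that $\langle v,v\rangle$ is a unit. Then $\cZ(v)$ is a regular divisor. Its only point is $y(\Lambda')$, for the unique lattice $\Lambda'$ of type $1$ containing $v$. It meets $\cV(\Lambda)$ if and only if $v\in\Lambda^{\vee}$, and then with multiplicity one. Two orthogonal vectors of unit norm give distinct divisors.

\subsection{Values of rational functions on the supersingular locus}

Given $M$, we assume that $H$ contains the ray class field of $F$ of modulus $M\infty$. We call a prime $\fQ$ of $\overline F$ \emph{admissible} if the prime $\fq$ of $F$ below it has degree one and does not divide $N_0$, and if $\Fr_{\fQ}=c_{\sigma}$ in $\Gal(H/F)$. Then $\fq$ is inert in $K$. By class field theory, it has a generator $\varpi\equiv1\pmod M$ which is negative at $\sigma$ and positive at the other real places. We fix such a generator.

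\begin{prop}\label{prop_key}
Let $\delta\in F^{\times}$ be negative at $\sigma$ and positive at the other real places. Let $\phi$ be an $R$-valued Schwartz function on $K\otimes_F\Af$ with $\phi(0)=0$, and let $f$ be a theta difference. Let $M$ be sufficiently divisible and let $P$ be a relation of level $\Gamma(M)$. After enlarging $H$ and $N_0$, there is a finite set $\cF\subset\cO_H[1/N_0]^{\times}\otimes R$ with the following property.

Let $\fQ$ be admissible, and put $\vartheta=\sum_{x\in K}\phi(x)\,\ee(\varpi\delta x\bar xz)$. There is $u\in\cF$ such that, for every $A$ with $q\equiv1\pmod{p^t}$ and every $\log$, some $m\in\MM_3$ satisfies
$$dm=fz_{\vartheta}\qquad\text{and}\qquad P(m)=\log_{\fQ}u .$$
\end{prop}
\begin{proof}
\emph{Step 1: the set $\cF$.} Write $f=\theta(\varphi)-\theta(h\varphi)$. Let $V=K\oplus L$ with the form $\delta x\bar x+\langle l,l\rangle$, and let $\Phi=\phi\otimes\varphi$. Choose also a $\Z$-valued Schwartz function $\Phi_0\geq0$ which is positive at $l_1$, $l_2$, $h^{-1}l_1$ and $h^{-1}l_2$. Take a level for $\mathrm{Sh}$ which fixes $\Phi$ and $\Phi_0$. Take $M$ so that $\Gamma(M)$ fixes $\phi$, $\varphi$ and the generating series of \S\ref{fact_modular}.

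Since $P$ is a relation, the divisor $\sum_{\nu\gg0}P_{\nu}Z(\nu,\Phi)$ is zero in $\mathrm{Pic}(\mathrm{Sh})\otimes\CC$. Let $\cZ$ be the union of the supports of the divisors $\cZ(\nu,\mathbf{1}_{\operatorname{supp}\Phi})$ with $P_{\nu}\neq0$. After enlarging $H$ and $N_0$, we obtain
$$\Psi\in\cO(\cM\smallsetminus\cZ)^{\times}\otimes R\qquad\text{with}\qquad\operatorname{div}\Psi=\sum_{\nu\gg0}P_{\nu}\,\cZ(\nu,\Phi).$$
We write such tensors multiplicatively, with exponents in $R$.

Let $\mathcal{D}$ be the support of $\cZ(1,\Phi_0)$, with its reduced structure. Its generic fibre is a reduced curve, which has a finite set $\mathcal{X}$ of singular points. After enlarging $H$ and $N_0$ again, these points extend to sections of $\cM$, and $\mathcal{D}$ is smooth over $\cO_H[1/N_0]$ away from them. We put
$$\cF=\{\Psi(x')^2/\Psi(x)^2 : x,x'\in\mathcal{X}\smallsetminus\cZ\}.$$
Nothing so far depends on $\fQ$. We may assume that all these data are unramified outside $N_0$, and that each $\nu\neq0$ with $P_{\nu}\neq0$ is a unit outside $N_0$.

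\emph{Step 2: a chain of Fermat curves.} Let $\fQ$ be admissible. If $M$ is sufficiently divisible, there is a unit idele $a$ of $K$ away from $\fq$ which fixes $\phi^{\fq}$ and satisfies $a\bar a=\varpi$. Indeed, the norm is surjective on units at the unramified places, and it is open at the finitely many bad places. The nearby space is therefore $V'=K\oplus L$ with the form $\varpi\delta x\bar x+\langle l,l\rangle$. We identify it with $V$ away from $\fq$ by $(x,l)\mapsto(ax,l)$. This preserves $\Phi^{\fq}$.

Let $L_0=\cO_{K,\fq}^2$. The group $\SU(L)$ is isotropic at $\fq$. By strong approximation, we can write $h^{\fq}=\gamma h_0$, where $\gamma\in\SU(L)(F)$ and $h_0$ fixes $\varphi^{\fq}$ and $\Phi_0^{\fq}$. The Bruhat--Tits tree of $\SU(L_{\fq})$ is connected. Hence there are self-dual lattices $L_0,L_1,\dots,L_k=\gamma^{-1}L_0$ such that the dual of $L_j\cap L_{j+1}$ is $\varpi^{-1}(L_j\cap L_{j+1})$. Put
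$$\Lambda_j=\cO_{K,\fq}\oplus L_j,\qquad y_j=y(\Lambda_j).$$
The lattices $\Lambda_j$ have type $1$, and $\Lambda_j\cap\Lambda_{j+1}$ has type $3$. So $y_j$ and $y_{j+1}$ lie on a common Fermat curve.

We have $\theta(\Phi^{\fq}\otimes\mathbf{1}_{\Lambda_0})=\vartheta\,\theta(\varphi)$. The substitution $l\mapsto\gamma l$ gives $\theta(\Phi^{\fq}\otimes\mathbf{1}_{\Lambda_k})=\vartheta\,\theta(h\varphi)$. Let $\mu_j$ be the function given by Lemma \ref{lem_weil} for the pair $\Lambda_j,\Lambda_{j+1}$, and put
$$m=\sum_{j=0}^{k-1}\theta(\Phi^{\fq}\otimes\mu_j)\in\MM_3 .$$
The coboundaries telescope, so $dm=z_{f\vartheta}=fz_{\vartheta}$. For $v\in V'$, put $w(v)=P_{\langle v,v\rangle}\Phi^{\fq}(v)$. We have $w(0)=0$, and
\begin{equation}\label{eq_Pm}
P(m)=\sum_j\sum_{v\in V'}w(v)\,\mu_j(v).
\end{equation}
This sum is finite because $V'$ is definite.

\emph{Step 3: the points $y_j$ avoid $\cZ$.} By \S\S\ref{fact_unif}--\ref{fact_ss}, we must show that no $v=(x,l)$ with $w(v)\neq0$ lies in $\Lambda_j$. For such a vector we would have $\phi(x)\neq0$. So $x$ would be a non-zero element of a fixed fractional ideal. We would also have $0<\varpi\delta x\bar x\leq\nu$ at every real place, where $\nu=\langle v,v\rangle$ lies in a fixed finite set. Taking norms to $\Q$ bounds $q$. This is excluded by enlarging $N_0$.

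\emph{Step 4: the end points lift.} The vectors $l_1,l_2$ are orthogonal of norm $1$, they lie in $\Lambda_0$, and $\Phi_0^{\fq}$ is positive on them. Hence $\mathcal{D}$ has two distinct branches $\cZ(l_1)$ and $\cZ(l_2)$ at the image of $y_0$, and it is not smooth there. So this image is the reduction modulo $\fQ$ of a point $x\in\mathcal{X}$. The same argument applies to $\gamma^{-1}l_1,\gamma^{-1}l_2\in\Lambda_k$, because $\Phi_0^{\fq}(\gamma^{-1}l_i)=\Phi_0^{\fq}(h^{-1}l_i)>0$. So the image of $y_k$ is the reduction of a point $x'\in\mathcal{X}$. By Step 3, neither $x$ nor $x'$ lies on $\cZ$. We put $u=\Psi(x')^2/\Psi(x)^2\in\cF$. This element does not depend on $A$ or on $\log$.

\emph{Step 5: the function $\Psi$ on a Fermat curve.} Fix $j$ and let $\Lambda=\Lambda_j\cap\Lambda_{j+1}$. Let $v\in\Lambda^{\vee}$ with $w(v)\neq0$. Since $\langle v,v\rangle$ is a unit, the image of $v$ in $\Lambda^{\vee}/\Lambda$ is non-zero and isotropic. It defines a point $[v]$ of $\cV(\Lambda)$. By \S\S\ref{fact_unif}--\ref{fact_ss}, the restriction of $\Psi$ to $\cV(\Lambda)$ has divisor
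$$\sum_{v\in V'\cap\Lambda^{\vee}}w(v)\,[v].$$
In particular $\sum w(v)=0$. The line $(\,\cdot\,,v)=0$ is the tangent to the Fermat curve at the $\FF_{q^2}$-point $[v]$, and it cuts out the divisor $(q+1)[v]$. Therefore $\Psi^{q+1}$ is a constant multiple of $\prod_v(\,\cdot\,,v)^{w(v)}$ on $\cV(\Lambda)$. Let $e'$ and $e''$ span $\Lambda_j/\Lambda$ and $\Lambda_{j+1}/\Lambda$. By Step 3 we can evaluate at both points, and we get
$$\left(\frac{\Psi(y_j)}{\Psi(y_{j+1})}\right)^{q+1}=\prod_{v\in V'\cap\Lambda^{\vee}}\left(\frac{(e',v)}{(e'',v)}\right)^{w(v)}.$$
The right-hand side lies in $\FF_{q^2}^{\times}\otimes R$. By Lemma \ref{lem_weil}, its logarithm is $-\sum_vw(v)\mu_j(v)$. (The logarithm factors through the norm, so the choice of an embedding of $\FF_{q^2}$ in $\overline{\FF}_q$ is irrelevant.) We multiply over $j$ and use that $q+1=2$ in $A$. By (\ref{eq_Pm}), this gives
$$2\log_{\fQ}\big(\Psi(x)/\Psi(x')\big)=-P(m),$$
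that is, $P(m)=\log_{\fQ}u$.
\end{proof}

We now combine the results of this section.

\begin{thm}\label{thm_finite}
Let $\eta:\cH^1\to R$ be a linear form and let $\sigma$ be a real place. After enlarging $H$ and $N_0$, there is a finite set $\cF\subset\cO_H[1/N_0]^{\times}\otimes R$ with the following property. For each admissible $\fQ$ there is $u(\fQ)\in\cF$ such that, for every $A$ with $q\equiv1\pmod{p^t}$ and every $\log$, we have in $A$:
$$\eta(\Td_{\fq}g)=\log_{\fQ}u(\fQ).$$
\end{thm}
\begin{proof}
The assertion is additive in $\eta$, and $\cH^1$ is a direct summand of $\bigoplus_{\fb}H^1(X_{\fb},\omega)$. We may therefore assume that $\eta$ is a linear form on one $H^1(X_{\fb},\omega)$. On this component, Lemma \ref{lem_theta} gives
$$V_{\fq}g=\sum_{\nu\gg0}a(\nu\varpi^{-1}\fb^{-1})\,\ee(\nu z)=\sum_{\delta}\vartheta_{\delta},\qquad\vartheta_{\delta}=\sum_{x\in K}\phi_{\delta}(x)\,\ee(\varpi\delta x\bar xz).$$
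Here $\delta$ runs through the elements of $\Delta$ which are negative exactly at $\sigma$.

Choose $f_1,\dots,f_r$ as in Proposition \ref{prop_massey}. Choose $M$ sufficiently divisible for all the triples $(\delta,\phi_{\delta},f_i)$, and then choose the relations $P_i$. Proposition \ref{prop_key} gives elements $u_{\delta,i}$ of fixed finite sets, and forms $m_{\delta,i}$, such that $dm_{\delta,i}=f_iz_{\vartheta_{\delta}}$ and $P_i(m_{\delta,i})=\log_{\fQ}u_{\delta,i}$. The forms $m_i=\sum_{\delta}m_{\delta,i}$ satisfy $dm_i=f_iz_{V_{\fq}g}$. By (\ref{eq_represents}) and Proposition \ref{prop_massey}, we may take $u(\fQ)=\prod_{\delta,i}u_{\delta,i}$.
\end{proof}

\section{Proof of the main theorem}\label{sec_proof}

\subsection{Independence of $p$}

We prove Theorem \ref{main_thm}. We must show that the isomorphisms $\xi_A$ of Proposition \ref{prop_reciprocity} are the reductions of a single map. Let $\eta$ belong to a finite set of generators of the dual of $\cH^1$. Then $\eta\circ\xi_A$ is the evaluation at some element $u_A\in U_g\otimes A$. It suffices to find $u\in U_g$ which reduces to $u_A$ for every $A$.

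Fix a real place $\sigma$ and write $c=c_{\sigma}$. Let $\cF$ be the set of Theorem \ref{thm_finite}. Choose a group of $S$-units $\cU$ such that $\cF\subset\cU\otimes R$, and write it additively. For admissible $\fQ$, the map $\log_{\fQ}$ is invariant under $c$. After applying $\frac12(1+c)$, we may thus assume that $\cF\subset\cU^c\otimes R$. We enlarge $N_0$ so that $p>|\cF|^2$, and so that the elements of $\cF$ remain distinct modulo every prime of $R$.

Proposition \ref{prop_reciprocity} and Theorem \ref{thm_finite} give, for every admissible $\fQ$ with $q\equiv1\pmod{p^t}$,
\begin{equation}\label{eq_compare}
\log_{\fQ}(u_A[c])=\eta(\Td_{\fq}g)=\log_{\fQ}u(\fQ)\quad\text{in }A .
\end{equation}
By Lemma \ref{lem_chebotarev}, every element of $\Hom(\cU^c,\Z/p^t\Z)$ is of the form $\log_{\fQ}$. This group is therefore the union, over $v\in\cF$, of the annihilators of $u_A[c]-v$. A proper subgroup has index at least $p>|\cF|$, so one of these annihilators is the whole group. Thus $u_A[c]$ is the reduction of a unique element $v_A\in\cF$.

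We claim that $v_A$ does not depend on $A$. It is enough to compare two rings $A_1$ and $A_2$ of characteristics $p_1^{t_1}$ and $p_2^{t_2}$, with $p_1\neq p_2$. Since $p_i>|\cF|^2$, the same count gives $\ell_i\in\Hom(\cU^c,\Z/p_i^{t_i}\Z)$ such that the induced map $\cF\to A_i$ is injective. Apply Lemma \ref{lem_chebotarev} with $N=p_1^{t_1}p_2^{t_2}$. We obt	ain one admissible prime $\fQ$ which realises both $\ell_1$ and $\ell_2$. The element $u(\fQ)$ is the same for the two rings, so (\ref{eq_compare}) gives
$$v_{A_1}=u(\fQ)=v_{A_2}.$$
Call this common value $v_{\sigma}$.

We now let $\sigma$ vary, enlarging $H$ and $\cU$ so that they serve for all $\sigma$. The tuple $(v_{\sigma})_{\sigma}$ lies in the image of the map of Lemma \ref{lem_ev} after reduction to every $A$. As the cokernel in $\bigoplus_{\sigma}\cU\otimes R$ is finitely generated, the tuple equals $(u[c_{\sigma}])_{\sigma}$ for some $u\in U_g$. The map is split injective, so $u$ reduces to $u_A$ for every $A$.

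We have obtained $\xi:U_g^{\vee}\to\cH^1$ which reduces to $\xi_A$ for all $A$. It satisfies (\ref{eq_conj}), and it is an isomorphism because each $\xi_A$ is one. \qed

\subsection{The real quadratic case}

We prove Corollary \ref{main_cor}. The dual form $g^*$ also has complex multiplication. Transposition identifies $U_{g^*}$ with $U_g$, and we let $\xi^*$ be the map given by Theorem \ref{main_thm} for $g^*$. Put $\chi_g(\fq)=\det\rho(\Fr_{\fQ})$. The reduction map for $g^*$ is then $-\chi_g(\fq)\red_{\fq}$.

Let $T'_{\fq}=\pi_{2*}(\fS_{\fq}\cup\pi_1^*(\cdot))$. The Atkin--Lehner automorphism at $\fq$ changes the sign of $\fS_{\fq}$, and its square is the diamond operator. Hence
$$T'_{\fq}g^*=-\chi_g(\fq)^{-1}\Td_{\fq}g^*=\xi^*(\log\red_{\fq}).$$

Serre duality pairs $\cH^i$ perfectly with the $g^*$-isotypic part of $H^{2-i}(X,\omega)$. The boundary does not contribute, since its cohomology is Eisenstein. So $B(\ell,\ell')=\langle\xi^*(\ell),\xi(\ell')\rangle$ is a perfect bilinear form on $U_g^{\vee}$. By the projection formula, we have modulo $p^t$:
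\begin{equation}\label{eq_dual}
\langle g^*,\Td_{\fq}\xi(\ell')\rangle=\langle T'_{\fq}g^*,\xi(\ell')\rangle=B(\log\red_{\fq},\ell').
\end{equation}
Take $\ell'=\log\red_{\fq'}$ with $\fq'\neq\fq$. The left-hand side becomes $\langle g^*,\Td_{\fq}\Td_{\fq'}g\rangle$. It changes sign when $\fq$ and $\fq'$ are exchanged, because the two Shimura classes anticommute. By Lemmas \ref{lem_chebotarev} and \ref{lem_ev}, the form $B$ is antisymmetric modulo every $p$, so it is alternating.

We can therefore define an isomorphism $\xi:\bigwedge^2U_g^{\vee}\to\cH^2$ by $\langle g^*,\xi(\ell\wedge\ell')\rangle=B(\ell,\ell')$. With this definition, (\ref{eq_dual}) reads $\Td_{\fq}\xi(\ell')=\xi(\log\red_{\fq}\wedge\ell')$. \qed

\end{document}
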